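\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Positive curvature near symmetric spaces]
{An obstruction to positive curvature near\\ symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} A compact symmetric space of higher rank has non-negative
sectional curvature, with many flat planes. We show that no deformation of its
metric can make the curvature positive at any finite order, provided no factor
has restricted root system of type $C$ or~$BC$. In particular, on
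${\mathrm{SU}}(n)$ for $n\geq3$, on the exceptional Lie groups, and on the real
Grassmannians of rank at least three, the symmetric metric admits no
real-analytic deformation to positive curvature. No symmetry is required of the
deformation.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}\label{introduction}
On a simply connected compact symmetric space $(M,g_0)$ of rank $r\geq2$, the
sectional curvature is non-negative and vanishes on the planes tangent to the
{\em flats\/}, the totally geodesic flat tori of dimension~$r$. The
{\em generalised Hopf conjecture\/} predicts that $M$ carries no metric of
positive sectional curvature (see~\cite{AK,Z}). The first place to look for a
counterexample is among the deformations
$$g_t=g_0+th+t^2h_2+\cdots,$$
and one is led to the {\em deformation problem\/}: can the curvature become
positive at some order in~$t$?

At first order, this is a question about the {\em Calabi operator\/}
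$\mathcal{C}$ of Costanza, Eastwood, Leistner, and McMillan~\cite{CELM}. If $X$
and $Y$ are orthonormal parallel fields on a flat, then the first variation of
the curvature of their span is
$$\textstyle-\frac12({\mathcal{C}}h)(X,Y,X,Y)=
-\frac12\big(\partial_X^2h(Y,Y)-2\partial_X\partial_Yh(X,Y)
+\partial_Y^2h(X,X)\big).$$
This has integral zero over the flat, so it cannot be positive. The argument
goes back to Berger~\cite{Berger} (see also~\cite{Strake,W1}). At higher orders
it breaks down. The expression above vanishes identically whenever $h$ is a
Killing tensor, these are plentiful~\cite{MN}, and Cheeger's
deformations~\cite{Cheeger} show that flat planes really can acquire positive
curvature at third order. Bourguignon, Deschamps, and Sentenac~\cite{BDS}
analysed variations of product metrics to all orders, obtaining an obstruction
in the absence of Killing fields. Left-invariant metrics on Lie groups are
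covered by Wallach's theorem~\cite{Wallach}, and their deformations are studied
by Huizenga and Tapp~\cite{HT}. There are also obstructions for metrics with a
large torus of isometries~\cite{AK}. We know of no earlier obstruction, valid
to all orders, for arbitrary deformations of a simply connected irreducible
symmetric space.

The purpose of this article is to provide one. Part of our method resembles
that of~\cite{CELM}, where an overdetermined equation on a locally symmetric space
is {\em prolonged\/} to a connection, the part accounted for by Killing fields
is split off, and a further differentiation yields a homogeneous equation for
what is left. In \S\ref{prolongation} we do this for the second fundamental
form of a nearly flat strip, the Bianchi identity closing the system. What is
left is parallel along the kernel of a root, and in \S\ref{holonomy} its
dangerous part is eliminated by holonomy. The strip is swept out from an
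extremal torus, constructed in \S\ref{extremal} from Percival's variational
principle~\cite{P}, with the frequency left free as in Mather's
theory~\cite{Mather}, by a finite-dimensional reduction in the manner
of~\cite{W2}. Its use in \S\ref{second_variation} is modelled on Synge's
argument~\cite{Synge} and on the smallest eigenvalue argument for homogeneous
metrics~\cite{HT,WZ}. The result is as follows, with all $C^k$ norms taken with
respect to~$g_0$.

\begin{thm}\label{main_thm}
Suppose $(M,g_0)$ is a simply connected compact symmetric space of rank~$r$,
none of whose irreducible factors has restricted root system of type $C$
or~$BC$. For every $N$ there are $k$, $C$, and $\delta>0$ such that every smooth
metric $g$ with $\|g-g_0\|_{C^k}\leq\delta$ satisfies
$$\min\sec_g\leq C\|g-g_0\|_{C^k}^N.$$
More precisely, if $\sec_g\geq0$, then there is a non-zero tangent vector $\xi$
and an $(r-1)$-dimensional subspace of $\xi^\perp$ such that
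$\sec_g(\xi,Z)\leq C\|g-g_0\|_{C^k}^N$ for all non-zero $Z$ in this subspace.
(For example, this holds on ${\mathrm{SU}}(3)$, on
${\mathrm{G}}_2/{\mathrm{SO}}(4)$, and on their product, but nothing is
asserted on ${\mathrm{Sp}}(2)$ or $S^2\times S^2$.)
\end{thm}

Here $A_1=C_1$ and $B_2=C_2$ count as type~$C$, so each factor has rank at least
two. By Cartan's classification~\cite[Chapter~X]{H}, the theorem applies to all
simply connected irreducible spaces of higher rank other than the Hermitian
ones, the quaternionic Grassmannians, and the groups~${\mathrm{Sp}}(n)$. For the
spaces to which it applies, it settles the deformation problem: no smooth family
has $\min\sec_{g_t}\geq ct^N$ for small $t>0$, whatever $c>0$ and $N$ may be.
For analytic families the conclusion is exact.

\begin{cor}\label{analytic}
Let $M$ be as in Theorem~\ref{main_thm}. Suppose $g_t$, for $t$ near
$0\in{\mathbb{R}}^d$, is a family of metrics through $g_0$ with $g_t(x)$
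real-analytic in $(t,x)$. Then, for all sufficiently small~$t$, the metric $g_t$
does not have positive sectional curvature.
\end{cor}
\begin{proof}
The function $m(t)=\min\sec_{g_t}$ is continuous and subanalytic. If $0$ were in
the closure of $\{m>0\}$, then curve selection and the \L ojasiewicz
inequality~\cite{BM} would give an analytic arc with $t(0)=0$ and
$m(t(s))\geq cs^{N-1}$ for small $s>0$, for some $N$ and $c>0$. But
$\|g_{t(s)}-g_0\|_{C^k}=O(s)$, so Theorem~\ref{main_thm} gives
$m(t(s))=O(s^N)$, a contradiction.
\end{proof}

We do not prove the generalised Hopf conjecture itself, nor even that $g_0$ has
a neighbourhood free of positively curved metrics (see~\S\ref{beyond}).

The hypothesis on the root system enters at just one point. Write $M=G/K$ with
$G$ a compact connected group of isometries, let $\fp=T_oM$, and let
$\fa\subset\fp$ be tangent to a flat. With the convention
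$R(U,V)=[\nabla_U,\nabla_V]-\nabla_{[U,V]}$, there is an orthogonal
decomposition $\fp=\fa\oplus\bigoplus_\alpha\fp_\alpha$ over the positive
restricted roots, in which the curvature of $g_0$ satisfies
\begin{equation}\label{roots}
R_0(V,V')=0\quad\mbox{and}\quad R_0(U,V)V'=\alpha(V)\alpha(V')U,\qquad
\mbox{for }V,V'\in\fa,\ U\in\fp_\alpha.\end{equation}
Since $M$ is simply connected, the {\em unit lattice\/}
$\Gamma=\{V\in\fa\mid\exp_oV=o\}$ is generated by the vectors
$2\pi\beta/|\beta|^2$, as $\beta$ runs over the
roots~\cite[Chapter~VII, Theorem~8.5]{H}. In particular,
$\alpha(\Gamma)\subseteq\pi{\mathbb{Z}}$ for each root~$\alpha$.

\begin{lemma}\label{lattice}
Under the hypothesis of Theorem~\ref{main_thm}, for each root $\alpha$ the
vectors $Y\in\Gamma$ with $\alpha(Y)=\pi$ span~$\fa$.
\end{lemma}
\begin{proof}
In an irreducible root system not of type $C$ or $BC$, every root lies in a
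subsystem of type $A_2$ or is a short root of type~$B$. In either case, there is
a root $\beta$ with $2\langle\alpha,\beta\rangle/|\beta|^2=1$. So the set in
question is non-empty. It is a coset of $\Gamma\cap\ker\alpha$, a lattice of
rank $r-1$, and it does not meet $\ker\alpha$.
\end{proof}

\section{Some generalities and orders of magnitude}\label{generalities}
Let $T=\fa/\Gamma$, with Haar measure of mass one, and let $f_0:T\to M$ be the
flat $\theta\mapsto\exp_o\theta$. By (\ref{roots}), parallel transport
identifies a section of $f_0^*TM$ with a function $U:\fa\to\fp$. We write
$$\textstyle U=U^0+U^\perp,\qquad U^\perp=\sum_\alpha U^\alpha,$$
with $U^0$ in $\fa$ and $U^\alpha$ in~$\fp_\alpha$. The Killing fields of $M$
restrict along $f_0$ to the space $\cK$ spanned by the constants in $\fa$ and by
the fields $\cos\alpha(\theta)\,U$ and $\sin\alpha(\theta)\,U$ for
$U\in\fp_\alpha$. These are well defined on~$T$. Therefore, the holonomy
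$\rho(V)$ around $V\in\Gamma$ is the identity on $\fa$ and is
$\cos\alpha(V)=\pm1$ on~$\fp_\alpha$, and sections of $f_0^*TM$ are the
functions with $U(\theta+V)=\rho(V)U(\theta)$. If
$\Lambda=\{\lambda\in\fa^*\mid\lambda(\Gamma)\subseteq2\pi{\mathbb{Z}}\}$, then
$2\alpha\in\Lambda$ and we have Fourier series
$$U^0=\sum_{\lambda\in\Lambda}U^0_\lambda e^{i\lambda(\theta)}
\quad\mbox{and}\quad
U^\alpha=\sum_{\lambda\in\alpha+\Lambda}U^\alpha_\lambda e^{i\lambda(\theta)}.$$

Fix a {\em Diophantine\/} vector $X_0\in\fa$, meaning that
$|\lambda(X_0)|\geq c|\lambda|^{-\tau}$ for some $c,\tau>0$ and all non-zero
$\lambda\in\Lambda$. Almost every vector will do. Throughout, we write
$$\partial=\partial_{X_0},\qquad a=\alpha(X_0)\neq0,\qquad j=\lambda(X_0).$$
Call a frequency $\lambda\in\alpha+\Lambda$ {\em resonant\/} if
$\lambda=\pm\alpha$. For all the others, since $\lambda\pm\alpha\in\Lambda$,
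\begin{equation}\label{diophantine}
\big||j|-|a|\big|\geq c'(1+|\lambda|)^{-\tau}\end{equation}
and we call $\lambda$ {\em low\/} or {\em high\/} according as $|j|<|a|$ or
$|j|>|a|$. Let $J_0=R_0(\,\cdot\,,X_0)X_0$. The Jacobi operator
$L=-\partial^2-J_0$ multiplies $U^\alpha_\lambda$ by $j^2-a^2$ and $U^0_\lambda$
by~$j^2$. Hence its kernel is $\cK$, and its inverse on $\cK^\perp$ is a Fourier
multiplier of polynomial growth. Let $\Pi$ be the $L^2$-orthogonal projection
onto~$\cK^\perp$.

The first assertion of Theorem~\ref{main_thm} follows from the second, being
trivial unless $\sec_g\geq0$. Suppose the second fails for some~$N$. Taking
$k=C=1/\delta=n$, we obtain a sequence of counterexamples $g_n\neq g_0$ with
$\sec_{g_n}\geq0$ and
$$\eps_n=\|g_n-g_0\|_{C^n}\to0.$$
{From} now on everything depends on~$n$, which we suppress and take to be large.
For smooth functions or sections, $U=O(\eps^m)$ will mean that {\em each
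derivative\/} of $U$ is bounded by a constant times $\eps^m$ on each compact set.
Thus $g=g_0+O(\eps)$. The {\em order\/} of $U$ is
$$\ord U=\sup\{m\mid U=O(\eps^m)\},$$
and we write $U=O(\eps^\infty)$ if it is infinite. The same notation applies to
sequences of numbers. For a contradiction, it suffices to find $\xi$ and a
subspace, as in the theorem, on which the curvature is $O(\eps^\infty)$.

Neither differentiation nor a Fourier multiplier of polynomial growth can lower
the order, so losses of derivatives and small divisors cost nothing. We need two
further observations of this kind.

\begin{lemma}\label{interpolation}
Suppose $U=O(1)$. If the $L^1$ norm of $U$ on each compact set has order at
least~$m$, then $\ord U\geq m$. On $T$, the same holds for the $H^{-1}$ norm.
\end{lemma}
\begin{proof}
By the usual interpolation inequalities, any $C^k$ norm is bounded by a multiple
of the weak norm to the power $1-\vartheta$ times a $C^l$ norm to the
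power~$\vartheta$, where $\vartheta\to0$ as $l\to\infty$.
\end{proof}

\begin{lemma}\label{iteration}
Let $D$ be either $L$ acting on~$\cK^\perp$, or $\partial$ acting on
$\fa$-valued functions of mean zero. Suppose $\mathcal{R}$ takes values in the
same space, with ${\mathcal{R}}(0)=O(\eps)$ and
$${\mathcal{R}}(\zeta)-{\mathcal{R}}(\zeta')=O(\eps^{m+1/2})\quad
\mbox{whenever}\enskip\zeta,\zeta'=O(\eps)\enskip\mbox{and}\enskip
\zeta-\zeta'=O(\eps^m).$$
Then there is $\zeta=O(\eps)$ with $D\zeta-{\mathcal{R}}(\zeta)=O(\eps^\infty)$.
The same is true with smooth dependence on parameters in a compact set.
\end{lemma}
\begin{proof}
Put $\zeta_0=0$ and $\zeta_{l+1}=D^{-1}{\mathcal{R}}(\zeta_l)$, so that
$\zeta_{l+1}-\zeta_l=O(\eps^{1+l/2})$. By a diagonal argument, we may let
$l(n)\to\infty$ so slowly that $\zeta=\zeta_{l(n)}$ satisfies
$\zeta-\zeta_l=O(\eps^{1+l/2})$ for each fixed~$l$.
\end{proof}

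Finally, write $\exp^0$ for the exponential map of~$g_0$. If
$f=\exp^0_{f_0}\eta$ with $\eta=O(\eps)$, we write $f=f_0+O(\eps)$ and identify
$f^*TM$ with $f_0^*TM$ by $g_0$-parallel transport along the short geodesics.
Under this identification, the metric $g$ and its curvature $R$ differ from the
constant tensors $g_0$ and $R_0$ by $O(\eps)$, and its Levi-Civita connection
$\nabla$ differs from componentwise differentiation by~$O(\eps)$.

\section{An extremal torus}\label{extremal}
For $f:T\to M$ and $X\in\fa$, set
$$\cE(f,X)=\frac12\int_Tg(\partial_Xf,\partial_Xf)-\langle X_0,X\rangle
\quad\mbox{and}\quad\kappa(f,X)=\nabla_X\partial_Xf.$$
The gradient of $\cE$ with respect to $f$ is~$-\kappa$. For the metric~$g_0$,
each $(\gamma\circ f_0,X_0)$ with $\gamma\in G$ is a critical point. These are
far from being minima, but we can minimise along them and pay for the remaining
directions with the square of the gradient.

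\begin{prop}\label{extremal_torus}
After replacing $g$ by $\gamma^*g$ for a suitable $\gamma\in G$, there are
$f=f_0+O(\eps)$ and $X=X_0+O(\eps)$ with the following properties.
\begin{enumerate}
\item[(i)] Both $\kappa(f,X)$ and $(\partial\cE/\partial X)(f,X)$ are
$O(\eps^\infty)$.
\item[(ii)] Suppose $f'=f_0+O(\eps)$ and $X'=X_0+O(\eps)$, and that
$\kappa'=\kappa(f',X')$ satisfies $\ord\Pi\kappa'\geq m$ and
$\ord\kappa'\geq m-1$, for some finite~$m$. Then
$$\cE(f',X')\geq\cE(f,X)-\delta',\quad\mbox{where}\enskip\ord\delta'\geq2m.$$
\end{enumerate}
\end{prop}
\begin{proof}
Write $f_\zeta=\exp^0_{f_0}\zeta$. For $\gamma\in G$ and
$|X-X_0|\leq\eps^{1/2}$, let $E(\zeta)=E(\zeta;\gamma,X)$ be the gradient of
$\zeta\mapsto\cE(\gamma\circ f_\zeta,X)$ for the fixed $L^2$ inner product on
sections of $f_0^*TM$. It is a second order differential expression in~$\zeta$.
For the metric $g_0$ it vanishes at $\zeta=0$ for every~$X$, and when $X=X_0$ its
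linearisation there is~$L$. Hence Lemma~\ref{iteration} applies to
${\mathcal{R}}=L-\Pi E$, with parameters $\gamma$ and $\eps^{-1/2}(X-X_0)$. We
obtain
$$\zeta(\gamma,X)\in\cK^\perp\quad\mbox{with}\quad\zeta(\gamma,X)=O(\eps)
\quad\mbox{and}\quad\Pi E(\zeta(\gamma,X))=O(\eps^\infty).$$
Choose $(\gamma,X)$ to minimise
$e(\gamma,X)=\cE(\gamma\circ f_{\zeta(\gamma,X)},X)$. Replacing $g$ by
$\gamma^*g$, we may suppose $\gamma=1$. Put $f=f_{\zeta(1,X)}$.

The derivatives of $\zeta$ with respect to the parameters lie in~$\cK^\perp$, so
they contribute only $O(\eps^\infty)$ to the derivatives of~$e$. In particular,
$$\frac{\partial e}{\partial X}=\frac{\partial\cE}{\partial X}+O(\eps^\infty)
=X-X_0+O(\eps).$$
So the minimum is not on the boundary $|X-X_0|=\eps^{1/2}$, we have
$X=X_0+O(\eps)$, and $\partial\cE/\partial X=O(\eps^\infty)$. Varying $\gamma$
along a Killing field $\chi$ shows that the inner product of $E$ with
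$\chi\circ f_0+O(\eps)$ is $O(\eps^\infty)$. The fields $\chi\circ f_0$ exhaust
the finite-dimensional space~$\cK$, so $E=O(\eps^\infty)$. As
$E=-(1+O(\eps))\kappa$, this proves~(i).

For (ii), the implicit function theorem on $G$ allows us to write
$f'=\gamma'\circ f_{\zeta'}$ with $\gamma'=1+O(\eps)$, $\zeta'\in\cK^\perp$, and
$\zeta'=O(\eps)$. Now $E(\zeta';\gamma',X')=-(1+O(\eps))\kappa'$, so
$\ord\Pi E(\zeta')\geq m$. Put $\zeta=\zeta(\gamma',X')$. Comparing
$\Pi E(\zeta')$ with $\Pi E(\zeta)$ and inverting $L$, we find
$$\textstyle\ord(\zeta'-\zeta)\geq\min\{m,\ \ord(\zeta'-\zeta)+\frac12\}$$
and hence $\ord(\zeta'-\zeta)\geq m$. By Taylor's theorem,
$$\cE(f',X')=e(\gamma',X')+\langle E(\zeta),\zeta'-\zeta\rangle_{L^2}
+\mbox{terms of order at least }2m.$$
The middle term is $O(\eps^\infty)$ because $\zeta'-\zeta\in\cK^\perp$, and
$e(\gamma',X')\geq e(1,X)=\cE(f,X)$.
\end{proof}

\section{Prolongation along a strip}\label{prolongation}
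Along $f$, let $\xi=\partial_Xf$ and $J=R(\,\cdot\,,\xi)\xi=J_0+O(\eps)$. We
first choose the planes whose curvature is to be estimated. We claim that there
are sections $Z_Y=Y+O(\eps)$ of $f^*TM$, linear in $Y\in\fa$, with
\begin{equation}\label{choice}
(JZ_Y)^\perp=0\quad\mbox{and}\quad
(\nabla_XZ_Y)^0=\mathrm{constant}+O(\eps^\infty).\end{equation}
Indeed, $J_0$ is invertible on~$\fa^\perp$, so the first condition says that
$Z_Y^\perp=BZ_Y^0$ for a homomorphism $B=O(\eps)$. Writing $Z_Y^0=Y+\zeta$ with
$\zeta$ of mean zero, the second condition is then solved by
Lemma~\ref{iteration} with $D=\partial$. We do this for a basis of $\fa$ and
extend by linearity.

Put $u_Y=\nabla_XZ_Y$ and, for $1\leq\mu<\infty$, consider the statement
\begin{equation}\tag{$\mathrm{H}_\mu$}
\ord u_Y\geq\mu\quad\mbox{for all }Y\in\fa.\end{equation}
It is true for $\mu=1$. Let us suppose that it holds for some $\mu$ and draw
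some consequences.

Fix $Y\in\fa$, write $b=\alpha(Y)$, and push $f$ along the $g$-geodesics tangent
to $Z_Y$ to form the {\em strip\/}
$$\Phi:T\times{\mathbb{R}}\to M,\qquad
\Phi(\theta,y)=\exp_{f(\theta)}\big(yZ_Y(\theta)\big).$$
Then $\Phi=\Phi_0+O(\eps)$, where $\Phi_0(\theta,y)=f_0(\theta+yY)$, and we
identify sections along $\Phi$ with $\fp$-valued functions as
in~\S\ref{generalities}. Along the strip, set
$$\begin{array}{c}
\xi=\partial_X\Phi,\qquad Z=\partial_y\Phi,\qquad u=\nabla_XZ=\nabla_y\xi,
\qquad\kappa=\nabla_X\xi,\\[4pt]
P=R(\xi,Z)Z,\qquad Q=R(Z,\xi)\xi,\qquad s=g(P,\xi)=g(Q,Z)\geq0.\end{array}$$
Both $u$ and $\kappa$ are $O(\eps)$. Since $\nabla_yZ=0$, commuting derivatives
gives
\begin{equation}\label{codazzi}
\nabla_yu=-P\quad\mbox{and}\quad\nabla_y\kappa=\nabla_Xu+Q.\end{equation}
To close this system we differentiate once more. Define $H$ by
$g(H,U)=g((\nabla_UR)(\xi,Z)Z,\xi)$. The second Bianchi identity says that
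$H=(\nabla_\xi R)(\xi,Z)Z+(\nabla_ZR)(Z,\xi)\xi$, that is,
\begin{equation}\label{bianchi}
H=\nabla_XP+\nabla_yQ-R(\kappa,Z)Z-R(\xi,u)Z-R(Z,u)\xi.\end{equation}

We now bring in the sign of the curvature. Let
$$\sigma=\min\{\mu,\ord u,\ord\kappa\}\geq1$$
and write $\equiv$ for equality modulo terms of order at least $\sigma+\frac13$.

\begin{lemma}\label{gradient}
We have $\ord s\geq2\sigma$ and $\ord P,\ord Q\geq\sigma$. Moreover,
$$H\equiv0,\qquad P^0\equiv Q^0\equiv0,\qquad aP^\alpha+bQ^\alpha\equiv0.$$
\end{lemma}
\begin{proof}
Let $\cE(y)=\cE(\Phi(\,\cdot\,,y),X)$. Then
$$\cE'(0)=-\int_Tg(\kappa,Z)\big|_{y=0}=O(\eps^\infty)\quad\mbox{and}\quad
\cE''(y)=\int_T\big(g(u,u)-s\big).$$
Translations of $T$ preserve~$\cE$, so we may apply
Proposition~\ref{extremal_torus}(ii) to $f'(\theta)=\Phi(\theta-yY,y)$ with
$X'=X$ and $m=\sigma$. Here $y$ may be any bounded sequence. Hence, uniformly
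for bounded~$y$, the quantity
$$\int_0^y(y-y')\int_Ts\;dy'=\int_0^y(y-y')\int_Tg(u,u)\;dy'+y\cE'(0)
-\big(\cE(y)-\cE(0)\big)$$
is bounded above by terms of order at least~$2\sigma$. As $s\geq0$,
Lemma~\ref{interpolation} gives $\ord s\geq2\sigma$.

Next, suppose $\phi\geq0$ on $[-1,1]$ is bounded in $C^3$, with
$\phi(0)=s\leq1$. Evaluating at $\pm s^{1/2}$ gives $|\phi'(0)|\leq Cs^{1/2}$.
If also $\phi''(0)=O(\eps)$, then evaluating at
$\pm\min\{(s/\eps)^{1/2},s^{1/3}\}$ gives
\begin{equation}\label{improved}
|\phi'(0)|\leq C\big((\eps s)^{1/2}+s^{2/3}\big).\end{equation}
At each point of the strip, apply this to
$$\phi(t)=g\big(R(\xi+tU,Z+tU')(Z+tU'),\xi+tU\big),$$
for which $\phi'(0)=2g(P,U)+2g(Q,U')$. The first estimate and
Lemma~\ref{interpolation} give $\ord P,\ord Q\geq\sigma$. By~(\ref{roots}),
$$\textstyle\frac12\phi''(0)=\sum_\alpha|bU^\alpha-aU'^\alpha|^2+O(\eps).$$
So (\ref{improved}) applies if $U,U'\in\fa$, or if $(U,U')=(aU'',bU'')$ with
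$U''\in\fp_\alpha$. Its right hand side is bounded by terms of order at least
$\min\{\sigma+\frac12,\frac43\sigma\}\geq\sigma+\frac13$. With
Lemma~\ref{interpolation}, this proves the assertions about $P^0$, $Q^0$, and
$aP^\alpha+bQ^\alpha$.

Finally, let $\phi(t)$ be the value of $g(R(\xi,Z)Z,\xi)$ after parallel
transport of $\xi$ and $Z$ along the $g$-geodesic with initial velocity~$U$.
Then $\phi'(0)=g(H,U)$, and $\phi''(0)=O(\eps)$ because $g_0$ has parallel
curvature. Thus (\ref{improved}) gives $H\equiv0$.
\end{proof}

Define $w^\alpha=-Q^\alpha/a$, so that $P^\alpha\equiv bw^\alpha$. We substitute
Lemma~\ref{gradient} into (\ref{codazzi}) and (\ref{bianchi}). Replacing $R$ by
$R_0$, the pair $(\xi,Z)$ by $(X_0,Y)$, and $\nabla_X,\nabla_y$ by
$\partial,\partial_y$ introduces errors of order at least $\sigma+1$. The
components in $\fa$ therefore satisfy
\begin{equation}\label{flat_part}
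\partial_yu^0\equiv0,\qquad\partial_y\kappa^0\equiv\partial u^0.\end{equation}
For the components in $\fp_\alpha$, omitting the superscript and
using~(\ref{roots}), we find
\begin{equation}\label{prolonged}
\partial_yu\equiv-bw,\qquad\partial_y\kappa\equiv\partial u-aw,\qquad
a\,\partial_yw\equiv b\,\partial w-b^2\kappa+2ab\,u.\end{equation}
This is the {\em prolonged system\/}. Some of its solutions are already present
for the metric~$g_0$: displacing the flat strip by a Jacobi field $\eta$, with
$\partial_y^2\eta+b^2\eta=0$, produces
$$u=\partial\partial_y\eta+ab\,\eta,\qquad\kappa=\partial^2\eta+a^2\eta,\qquad
w=b\,\partial\eta-a\,\partial_y\eta.$$
We split these off by passing to the combination
\begin{equation}\label{v}
v=au-b\kappa+\partial w,\end{equation}
which vanishes on all of them. {From} (\ref{prolonged}),
$\partial_yv\equiv\partial(\partial_yw-bu)$ and $a\,\partial_yw\equiv bv+ab\,u$.
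Hence the system becomes triangular:
\begin{equation}\label{triangular}
\partial_yv\equiv\frac ba\,\partial v,\qquad
\partial_y\left[\!\begin{array}{c}u\\ w\end{array}\!\right]\equiv
\left[\!\begin{array}{c}-bw\\ bu+(b/a)v\end{array}\!\right],\qquad
\partial_y\kappa\equiv\partial u-aw.\end{equation}

At $y=0$ we have $u=u_Y$ and $\kappa=O(\eps^\infty)$, whilst $w^\alpha=0$
by~(\ref{choice}). So the initial data for (\ref{flat_part}) and
(\ref{triangular}) have order at least~$\mu$. Solving these equations in turn,
the first of (\ref{triangular}) by translation and the rest as ordinary
differential equations in~$y$, we find that $u$ and $\kappa$ have order at least
$\min\{\mu,\sigma+\frac13\}$. By the definition of~$\sigma$, this forces
$\sigma=\mu$. We have proved the following.

\begin{prop}\label{transport}
Suppose $(\mathrm{H}_\mu)$ holds. Then, for every $Y\in\fa$,
$$\textstyle\ord g(JZ_Y,Z_Y)\geq2\mu\quad\mbox{and}\quad
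\ord JZ_Y\geq\mu+\frac13.$$
For each root~$\alpha$, modulo terms of order at least $\mu+\frac13$,
\begin{equation}\label{transported}
\textstyle v^\alpha(\theta,y)\equiv
a\,u_Y^\alpha\big(\theta+\frac bayX_0\big).\end{equation}
\end{prop}

If $(\mathrm{H}_\mu)$ holds for every~$\mu$, then the quadratic form
$Y\mapsto g(JZ_Y,Z_Y)$ is $O(\eps^\infty)$. At any point of $T$, take $Y$ in the
orthogonal complement of $X_0$ in $\fa$ and project $Z_Y$ onto~$\xi^\perp$. This
does not change $g(JZ_Y,Z_Y)$ and moves $Z_Y$ by only $O(\eps)$, so it produces
the subspace sought in~\S\ref{generalities}. Thus, we are reduced to a single
inductive step.

\begin{prop}\label{reduction}
To prove Theorem~\ref{main_thm}, it is enough to show that $(\mathrm{H}_\mu)$
implies $(\mathrm{H}_{\mu+1/6})$.
\end{prop}

\section{Holonomy and the low frequencies}\label{holonomy}
If $Y\in\Gamma$, then $\Phi_0$ has period one in~$y$. The strip $\Phi$ need not
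close up, but we shall see that it drifts only slowly, and this is in conflict
with~(\ref{transported}). Call a section along $\Phi_0$ {\em periodic\/} if it is
annihilated by
$$(\Delta U)(\theta,y)=\rho(Y)U(\theta,y+1)-U(\theta,y).$$
Let $\cP$ denote the sections $\sum_{l=0}^dy^lU_l$, where $d$ is independent of
$n$ and the $U_l$ are periodic and~$O(1)$. Such a section is annihilated
by~$\Delta^{d+1}$. The following is the classical expansion in secular terms.

\begin{lemma}\label{secular}
Suppose $Y\in\Gamma$. For every $m$ there is an integer $l$ such that
$\Delta^lv^\alpha=O(\eps^m)$.
\end{lemma}
\begin{proof}
Write $\Phi=\exp^0_{\Phi_0}\eta$ with $\eta=O(\eps)$. The equation
$\nabla_y\partial_y\Phi=0$ takes the form
$$\partial_y^2\eta+R_0(\eta,Y)Y=\eps\Psi_1(\eta,\partial_y\eta)
+\Psi_2(\eta,\partial_y\eta).$$
Here $\Psi_1$ and $\Psi_2$ are smooth fibre-preserving maps, periodic in $y$ and
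bounded with all their derivatives, and $\Psi_2$ vanishes to second order at the
origin. We claim that $\eta\in\eps\cP+O(\eps^m)$ for all~$m$. This is trivial for
$m=1$. If it holds for~$m$, then Taylor's theorem puts the right hand side in
$\eps\cP+O(\eps^{m+1})$.

Now solve for $\eta$ by variation of constants, with initial data $O(\eps)$. On
$\fp_\alpha$ with $b\neq0$, the fundamental solutions $\cos by$ and $\sin by$ are
multiplied by $\cos b=\rho(Y)|_{\fp_\alpha}$ under $y\mapsto y+1$. On the
remaining components $\rho(Y)=1$ and the fundamental solutions are $1$ and~$y$.
A polynomial in $y$ with coefficients of period one has a primitive of the same
kind. Therefore variation of constants preserves~$\cP$, and the claim follows
for~$m+1$.

By (\ref{v}), the section $v^\alpha$ is a smooth function of a finite jet
of~$\eta$, periodic in $y$ and bounded with all its derivatives. By Taylor's
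theorem again, $v^\alpha\in\cP+O(\eps^m)$.
\end{proof}

Let $u_Y^{\mathrm{low}}$ denote the part of $u_Y^\perp$ with low frequencies.

\begin{prop}\label{low}
Suppose $(\mathrm{H}_\mu)$ holds. Then $\ord u_Y^{\mathrm{low}}\geq\mu+\frac13$
for all $Y\in\fa$.
\end{prop}
\begin{proof}
Fix a root~$\alpha$. Since $u_Y^\alpha$ is linear in~$Y$, Lemma~\ref{lattice}
allows us to suppose that $Y\in\Gamma$ and $b=\pi$. Then $\rho(Y)=-1$
on~$\fp_\alpha$. Choose $l$ by Lemma~\ref{secular} with $m=\mu+1$, apply
$\Delta^l$ to (\ref{transported}), and set $y=0$. We find that
$$\sum_{\lambda\in\alpha+\Lambda}\big(1+e^{i\pi j/a}\big)^l
(u_Y)^\alpha_\lambda\,e^{i\lambda(\theta)}$$
has order at least $\mu+\frac13$. For a low frequency, (\ref{diophantine}) gives
$$\big|1+e^{i\pi j/a}\big|=2\cos\frac{\pi j}{2a}\geq
2\Big(1-\frac{|j|}{|a|}\Big)\geq c''(1+|\lambda|)^{-\tau}.$$
So the low part of $u_Y^\alpha$ is recovered by a Fourier multiplier of
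polynomial growth.
\end{proof}

\section{The second variation}\label{second_variation}
The other frequencies are controlled by the extremality of $(f,X)$. In view of
Proposition~\ref{reduction}, the following completes the proof of
Theorem~\ref{main_thm}.

\begin{prop}\label{step}
Suppose $(\mathrm{H}_\mu)$ holds. Then $\ord u_Y\geq\mu+\frac16$ for all
$Y\in\fa$.
\end{prop}
\begin{proof}
In this proof we work along $f$ only, and write $Z=Z_Y$ and $u=u_Y$. Let
$\bar u\in\fa$ be the mean of~$u^0$, so that $u^0=\bar u+O(\eps^\infty)$
by~(\ref{choice}). Define a real section $A$ by $A^0=0$ and
$$A^\alpha_\lambda=\left\{\begin{array}{cl}
0&\mbox{if $\lambda$ is low,}\\[3pt]
iu^\alpha_\lambda/j&\mbox{if $\lambda$ is resonant,}\\[3pt]
iju^\alpha_\lambda/(j^2-a^2)&\mbox{if $\lambda$ is high,}\end{array}\right.$$
and put $W=Z+A$ and $V=-2\bar u$. By (\ref{diophantine}), both $A$ and $V$ have
order at least~$\mu$. We vary the torus and its frequency together:
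$$f_t=\exp_f(tW)\quad\mbox{and}\quad X_t=X+tV,\qquad\mbox{with}\enskip
t=\eps^{2\mu+1}.$$

Firstly, by Proposition~\ref{extremal_torus}(i),
$$\kappa(f_t,X_t)=t\big(\nabla_X\nabla_XW+JW+2\nabla_X\partial_Vf\big)+O(t^2).$$
Now $\nabla_X\partial_Vf=O(\eps)V$ and $\ord JZ\geq\mu+\frac13$. So, modulo terms
of order at least $\mu+\frac13$, the bracket is $\partial u-LA$. Its high
frequencies vanish by the choice of~$A$, its resonant frequencies lie in~$\cK$,
its component in $\fa$ is $O(\eps^\infty)$, and its low frequencies have order
at least $\mu+\frac13$ by Proposition~\ref{low}. Thus
Proposition~\ref{extremal_torus}(ii) applies with $m=(2\mu+1)+\mu+\frac13$.

Secondly, again by Proposition~\ref{extremal_torus}(i),
$$\textstyle\cE(f_t,X_t)=\cE(f,X)+\frac12t^2{\mathcal{H}}+O(t^3),$$
where
$${\mathcal{H}}=\int_T|\nabla_XW+\partial_Vf|_g^2-g(JW,W)
+2g(\partial_Xf,\nabla_VW).$$
Comparing the two, $\mathcal{H}$ is bounded below by terms of order at least
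$2\mu+\frac23$.

It remains to evaluate~$\mathcal{H}$. Integrating by parts twice, and using
$\nabla_V\partial_Xf=\nabla_X\partial_Vf$, we have
$\int g(\partial_Xf,\nabla_VW)=\int g(\partial_Vf,\nabla_XW)$. Also,
$$g(JW,W)=g(JZ,Z)+2g(JZ,A)+g(JA,A),$$
in which the middle term has order at least $2\mu+\frac13$. Modulo terms of that
order, therefore,
$${\mathcal{H}}=-\int_Tg(JZ,Z)+\int_T\big(|u+\partial A|^2
-\langle J_0A,A\rangle\big)+4\langle\bar u,V\rangle+|V|^2.$$
The components in $\fa$ contribute
$|\bar u|^2+4\langle\bar u,V\rangle+|V|^2=-3|\bar u|^2$. A frequency
$\lambda\in\alpha+\Lambda$ contributes
$$|u^\alpha_\lambda+ijA^\alpha_\lambda|^2-a^2|A^\alpha_\lambda|^2
=\left\{\begin{array}{cl}
|u^\alpha_\lambda|^2&\mbox{if $\lambda$ is low,}\\[3pt]
-|u^\alpha_\lambda|^2&\mbox{if $\lambda$ is resonant,}\\[3pt]
-a^2|u^\alpha_\lambda|^2/(j^2-a^2)&\mbox{if $\lambda$ is high.}
\end{array}\right.$$
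We conclude that
\begin{equation}\label{key_inequality}
\int_Tg(JZ,Z)+3|\bar u|^2+\sum_{\mathrm{resonant}}|u^\alpha_\lambda|^2
+\sum_{\mathrm{high}}\frac{a^2|u^\alpha_\lambda|^2}{j^2-a^2}
\leq\|u^{\mathrm{low}}\|_{L^2}^2+\delta',\end{equation}
where $\ord\delta'\geq2\mu+\frac13$. Every term on the left is non-negative and,
by Proposition~\ref{low}, the right hand side has order at least $2\mu+\frac13$.
Since $j^2-a^2\leq C|\lambda|^2$, the $H^{-1}$ norm of $u$ has order at least
$\mu+\frac16$, and Lemma~\ref{interpolation} finishes the proof.
\end{proof}

\section{Concluding remarks}
\subsection{Some examples}
Amongst Lie groups, Theorem~\ref{main_thm} covers ${\mathrm{SU}}(n)$ for
$n\geq3$, ${\mathrm{Spin}}(n)$ for $n\geq6$, and the five exceptional groups. It
also covers
\begin{itemize}
\item ${\mathrm{SU}}(n)/{\mathrm{SO}}(n)$ and
${\mathrm{SU}}(2n)/{\mathrm{Sp}}(n)$ for $n\geq3$,
\item the Grassmannians of oriented $p$-planes in ${\mathbb{R}}^{p+q}$ for
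$p,q\geq3$,
\item the nine exceptional spaces $G/K$, with $G$ simple, that are neither
Hermitian nor of rank one.
\end{itemize}
It holds for products of these, with any scaling of the factors, and it passes
to quotients by lifting the metric.

\subsection{The excluded types}
If $\alpha$ is a longest root of type $C$ or~$BC$ and $M$ is simply connected,
then $\alpha(\Gamma)=2\pi{\mathbb{Z}}$, so Lemma~\ref{lattice} fails. The
frequency $\lambda=0$ now belongs to $\alpha+\Lambda$, and the corresponding
solution of (\ref{transported}) is periodic for every $Y\in\Gamma$. It survives
the argument of \S\ref{holonomy} and appears on the right hand side
of~(\ref{key_inequality}), where it leaves room for positive curvature. Our
method does not decide whether this room can be used. In particular, it says
nothing about products of spheres.

\subsection{Beyond all orders}\label{beyond}
Theorem~\ref{main_thm} does not exclude a sequence of positively curved metrics
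converging smoothly to~$g_0$. It says that their minimum curvature would have to
be smaller than every power of their distance from~$g_0$, in the sense stated
there. By Corollary~\ref{analytic}, such a sequence cannot be found within a
finite-dimensional analytic family. The errors $O(\eps^\infty)$ in our proof come
from the small divisors in Lemma~\ref{iteration} and from the slow drift in
Lemma~\ref{secular}. Whether $g_0$ has a neighbourhood containing no positively
curved metric remains open.

\end{document}
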